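\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{Rem}{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\S{\mathcal S}
\def\v{\mathbf v}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

\title{Fitting Gaussian mixtures and other polynomial models\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Penalized maximum likelihood estimates a multivariate Gaussian mixture at the rate $1/n$ in squared Hellinger distance, up to logarithms and the number of parameters. We ask how much of this guarantee can be obtained in polynomial time. Our main result is a general approximation theorem: for every fixed polynomial expression in unknown tensors, the least squares problem can be solved within a factor $1+\varepsilon$, in time linear in the size of the data. This covers the moment equations of mixtures with unequal covariances, tensor networks on arbitrary graphs, partition rank and sums of powers of forms. No genericity is assumed and the rank is not increased. For Gaussian mixtures with variable selection, we deduce a polynomial-time estimator with rate $n^{-1/2}$, and we show that this exponent is optimal under the planted clique conjecture. For overlapping components with variance ratio $\rho$, the optimal exponent is $\min\{1,\rho/(2\rho-2)\}$.
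\end{abstract}

\section{Introduction}

In model-based clustering, the data density is estimated by a Gaussian mixture and each observation is assigned to its most probable component. Maugis and Michel (2011) proved an oracle inequality for a penalized maximum likelihood estimator which selects the number of components and the relevant variables. Maugis-Rabusseau and Michel (2013) showed that, in dimension one, this estimator adapts to the regularity of the density, and they raised the question of a multivariate theory. These results concern a global maximizer of the likelihood. With many variables no efficient way of finding this maximizer is known, so a multivariate theory should also say which rates are reached by estimators that can be computed.

We first recall the variable selection framework. We observe independent vectors $X_1,\dots,X_n$ of $\R^Q$ with common density
\begin{equation}\label{model}
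s=\sum_{u=1}^k w_u\,\phi_{\mu_u,\Sigma_u},\qquad w_u\ge0,\quad \sum_{u=1}^kw_u=1,
\end{equation}
where $\phi_{\mu,\Sigma}$ is the density of $\mathcal N(\mu,\Sigma)$ and $\phi=\phi_{0,I}$. There is an unknown set $\v$ of at most $d$ relevant variables: each $\mu_u$ vanishes outside $\v$, and each $\Sigma_u-I$ vanishes outside $\v\times\v$. The loss is $d_H^2(s,s')=1-\int\sqrt{ss'}$. For fixed $k$ and bounded parameters, the inequality of Maugis and Michel (2011) bounds the risk by $d^2/n$, up to logarithmic factors. It requires no separation between components and no lower bound on the weights.

Much less is known for efficient estimators. Mixtures with a fixed number of components can be learned in polynomial time (Moitra and Valiant, 2010; Belkin and Sinha, 2010; Bakshi et al., 2022), at a rate $n^{-c}$ with a small exponent $c$ depending on $k$. Liu and Moitra (2022) reach a nearly optimal robustness to contamination when the weights are bounded below, but their estimator is not a Gaussian mixture. The minimax Hellinger rate has recently been attained efficiently, up to logarithms, in dimension one (Compton and Li, 2026). He and Cheng (2026) attain it for identity covariances and means in a fixed ball, which answers a question of Doss et al.\ (2023). The lower bound of Diakonikolas et al.\ (2017) concerns the power of the dimension, and does not exclude a risk of order $d^C/n$.

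The link between estimation and computation goes through the method of moments. Moment tensors are easy to estimate at the rate $n^{-1/2}$. The difficulty is to find parameters which reproduce them to the same accuracy, that is, to solve a nonconvex least squares problem with a bounded \emph{relative} error. For low-rank matrices, a random sketch spans a nearly optimal solution (Sarl\'os, 2006). Song et al.\ (2019) and Mahankali et al.\ (2024) give relative error algorithms for the CP, Tucker and tensor train formats. For general tensor networks, the latter authors have to increase the rank. These methods solve a regression problem in one factor at a time. They do not apply to the moments of (\ref{model}), where unknown quadratic forms are multiplied by themselves and then symmetrized. Problems of this kind have been solved under nondegeneracy or smoothing assumptions (Garg et al., 2020; Chen et al., 2023), and for exact data over finite fields (Bhattacharyya, 2014).

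We prove that all these problems admit a relative error approximation scheme, and that a single procedure serves for all of them. To our knowledge this is new for Gaussian mixtures with unequal covariances, for tensor rings and for sums of powers of quadratic forms. We then determine the best exponent of $n$ that a polynomial-time estimator can reach in (\ref{model}). The upper bounds are unconditional. The lower bounds assume the planted clique conjecture, and show that the oracle inequality above has no polynomial-time counterpart, even for $k=2$.

The main results are stated in Section~\ref{s:main}. The models are introduced in Section~\ref{s:models} and the approximation result is given in Section~\ref{s:approx}. The lower bound is stated in Section~\ref{s:lower}, and the estimator is described in Section~\ref{s:adapt}. These three results are proved in Sections~\ref{p:approx}, \ref{p:lower} and~\ref{p:adapt}. Technical results on moments are gathered in the appendix.

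\section{Main results}\label{s:main}

Throughout, running time is counted in real arithmetic operations, comparisons, evaluations of $\sqrt{\cdot}$, $\exp$ and $\ln$, and draws of uniform or standard Gaussian variables. Bit complexity is not considered.

\subsection{Polynomial models and density classes}\label{s:models}

Fix two positive integers $N$ and $q$, and split the variables $t=(t_1,\dots,t_d)$ into $q$ blocks. Let $\mathcal P$ be the space of real polynomials in $t$ of degree at most $N$, with the Fock inner product
$$\langle t^\alpha,t^\beta\rangle=\alpha!\,\mathbf 1_{\alpha=\beta}.$$
A \emph{form of type} $e=(e_1,\dots,e_q)$, where $1\le\sum_b e_b\le N$, is a polynomial which is homogeneous of degree $e_b$ in block $b$, for each $b$. Its norm is $\sqrt{e!}$ times the Frobenius norm of the corresponding partially symmetric tensor. Thus $q=1$ gives symmetric tensors, and $e=(1,\dots,1)$ gives ordinary tensors of order $q$. Every polynomial is the orthogonal sum of a constant and of one form of each type. These forms are called its \emph{components}.

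A subspace $W$ of $\mathcal P$ is \emph{graded} if it is spanned by forms. We write $\A(W)$ for the span of $1$ and of all products of forms of $W$ of total degree at most $N$. For a tuple $y$ of forms, $\A(W,y)$ is defined in the same way from $W$ and $y$.

Let $\zeta_1,\dots,\zeta_m$ be indeterminates, each with a prescribed type. A \emph{$W$-expression} is a formal polynomial
$$H(\zeta)=\sum_\alpha f_\alpha\zeta^\alpha,\qquad f_\alpha\in\A(W),\qquad \deg f_\alpha+\sum_i\alpha_i\deg\zeta_i\le N .$$
Its size is $[H]=\max_\alpha\|f_\alpha\|$. It is \emph{homogeneous} if all its terms have the same total type. Substituting forms $y_i$ of the prescribed types gives a polynomial $H(y)\in\A(W,y)$. In applications, $W$ is spanned by the components of the data $T$, and $H(y)$ is the difference between $T$ and the model with parameter $y$.

We consider two classes of densities of the form (\ref{model}).
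\begin{enumerate}
\item \textbf{Bounded parameters.} Given $\bar\mu>0$ and $0<\underline\lambda\le1\le\bar\lambda$, the class $\S(k,d,Q)$ is defined by requiring that $\mu_u\in[-\bar\mu,\bar\mu]^Q$ and that the spectrum of $\Sigma_u$ lies in $[\underline\lambda,\bar\lambda]$.
\item \textbf{Overlapping components.} Given $\rho>1$ and $B\ge\rho-1$, the class $\S_\rho(k,d,Q)$ is defined by requiring that $|\mu_u|\le B$, that $\|\Sigma_u-I\|_F\le B$, and that the spectrum of $\Sigma_u$ lies in $[1,\rho]$.
\end{enumerate}

\subsection{Approximation result}\label{s:approx}

\begin{thm}\label{T1}
There is a constant $C=C(N,q)$ with the following property. Let $m\ge2$, let $\varepsilon\in(0,1)$, and let $W_0$ be a graded space of dimension at most $m$. From a basis of $W_0$, a randomized procedure computes in $2^{(m/\varepsilon)^C}d^N$ operations a list of at most $2^{(m/\varepsilon)^C}$ graded spaces, each of dimension at most $m^C$.

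For every tuple of forms $y=(y_1,\dots,y_m)$, with probability at least $3/4$, one space of the list contains forms $\hat y_1,\dots,\hat y_m$ of the same types such that
\begin{equation}\label{contract}
\|H(\hat y)\|\le(1+\varepsilon)\,\|H(y)\|\qquad\text{for every $W_0$-expression }H.
\end{equation}
\end{thm}

The list depends on the data only, and the same $\hat y$ serves for all expressions. Since the spaces have bounded dimension, one can optimize over each of them.

\begin{cor}\label{C1}
Let $R\ge2$, let $\tau\in(0,1]$, and let $\mathcal W$ be a product of closed subintervals of $[-R,R]$, of dimension at most $m$. Let $G(w,\zeta)=\sum_{|\beta|\le N}w^\beta H_\beta(\zeta)$, where the $H_\beta$ are $W_0$-expressions of size at most $R$. In
$$2^{(m/\varepsilon)^C}\left\{d^N+\ln(R/\tau)\right\}$$
operations, one can compute $\hat w\in\mathcal W$ and forms $\hat y_i$ of norm at most $(1+\varepsilon)R$ such that, with probability at least $3/4$,
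$$\|G(\hat w,\hat y)\|\le(1+\varepsilon)\min_{w\in\mathcal W,\ \max_i\|y_i\|\le R}\|G(w,y)\|+\tau .$$
\end{cor}

\begin{Rem}
Corollary~\ref{C1} applies to the following approximations of an arbitrary tensor $T$ of fixed order.
\begin{itemize}
\item Tensor rings $\sum_{i_1,\dots,i_q\le r}y^{(1)}_{i_1i_2}y^{(2)}_{i_2i_3}\cdots y^{(q)}_{i_qi_1}$, where $y^{(b)}_{ij}$ is linear in block $b$. The same holds for the tensor network of any fixed graph, with bond dimension $r$.
\item Sums $\sum_{i\le r}y_iy_i'$ of products of forms of prescribed types. Enumerating the types gives slice rank, partition rank and strength at most $r$.
\item Sums of powers $\sum_{i\le r}w_iy_i^j$ of forms of any degree.
\item The moments of order at most $N$ of a mixture of $r$ Gaussians, see (\ref{gen}).
\end{itemize}
In each case the output has the prescribed value of $r$, and the cost is $2^{\mathrm{poly}(r/\varepsilon)}$ times $d^N+\ln(R/\tau)$.
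\end{Rem}

\begin{Rem}
The parameters $R$ and $\tau$ are present because a best approximation need not exist. They enter the cost only through a logarithm. Taking $\varepsilon=0$ is NP-hard already for rank one (Hillar and Lim, 2013). Under the exponential time hypothesis, a cost $2^{r^{1-o(1)}}$ is necessary already for the CP format (Song et al., 2019). For the formats that they treat, the earlier algorithms have much better exponents than ours.
\end{Rem}

\begin{proof}[Sketch of the proof]
The procedure only multiplies polynomials and translates them by random vectors. After translation, an expression is linear in the unknown forms of highest degree, modulo products of forms of lower degree. This yields a Markov inequality. By induction on the degree, we obtain new unknowns $z$ in which all the coefficients of $H$ are bounded by a multiple of $\|H(y)\|$ (Proposition~\ref{P1}). An additive error in these unknowns is therefore a relative error in the original problem. It remains to project $z$ on a space which is nearly stable under differentiation.
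\end{proof}

The translation step is inspired by the shift argument of Draisma (2019), and the induction on the degree by Ananyan and Hochster (2020). The projection step is an energy increment argument, as in Frieze and Kannan (1999).

\subsection{Lower bound}\label{s:lower}

Consider a graph on $2n$ vertices whose edges are independent and present with probability $1/2$. Under the alternative, each vertex is selected independently with probability $p$, and all the edges between selected vertices are added. We use the planted clique conjecture (Jerrum, 1992; Berthet and Rigollet, 2013) in the following form, in our model of computation.

\medskip\noindent
\textbf{(PC)} \emph{For every $a\in(0,1/2)$ and $p=n^{-1/2-a}$, the sum of the two error probabilities of any randomized polynomial-time test stays bounded away from zero as $n\to\infty$.}
\medskip

An estimator is called \emph{polynomial-time} if it is computed in time polynomial in $n$ and $Q$, and returns a density which can be evaluated in such time. This density need not be a mixture.

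\begin{thm}\label{T2}
Assume (PC). Let $k\ge2$, $Q=n$ and $d=\lceil(\ln n)^4\rceil$. For every $a>0$, every polynomial-time estimator $\tilde s$ satisfies, for $n$ large enough,
$$\sup_{s\in\S(k,d,Q)}\E\,d_H^2(s,\tilde s)\ge n^{-\frac12-a},$$
and, if $\rho>2$,
$$\sup_{s\in\S_\rho(k,d,Q)}\E\,d_H^2(s,\tilde s)\ge n^{-\frac{\rho}{2\rho-2}-a}.$$
\end{thm}

For these values of $d$ and $Q$, the risk of penalized maximum likelihood is $1/n$ up to a power of $\ln n$.

\subsection{Adaptive density estimation}\label{s:adapt}

Let $\mathrm{He}_\alpha$ denote the Hermite polynomials, and let $h_\alpha=\E\,\mathrm{He}_\alpha(X_1)$. The generating function of these moments is
\begin{equation}\label{gen}
F_s(t)=\sum_\alpha h_\alpha\frac{t^\alpha}{\alpha!}=\sum_{u=1}^kw_ue^{\theta_u(t)},\qquad
\theta_u(t)=\mu_u\cdot t+\tfrac12\,t^\top(\Sigma_u-I)\,t .
\end{equation}
We identify a Gaussian with its exponent $\theta$, so that $\|\theta-\theta'\|^2=|\mu-\mu'|^2+\frac12\|\Sigma-\Sigma'\|_F^2$. We set $N=4^k$ and write $\|F\|_N$ for the Fock norm of the Taylor polynomial of degree $N$ of $F$. Let $b_n=C_0(\ln nQ)^Nn^{-1/2}$, where $C_0$ is a large constant depending on $k$ and on the bounds of the class.

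For $\S_\rho(k,d,Q)$, we also fix $\nu\in[1,2]$ with $\nu<\rho/(\rho-1)$, and then $\rho'>\rho$ with $\nu<\rho'/(\rho'-1)$. The estimator $\hat s$ is built in three steps.
\begin{enumerate}
\item \textbf{Selection.} Compute the empirical moments $\hat h_\alpha$ for $|\alpha|\le N$. Let $\hat\v$ be the set of variables which occur in some $\alpha$ with $|\hat h_\alpha|>b_n$. Let $T=\sum\hat h_\alpha t^\alpha/\alpha!$, where the sum is over the indices $|\alpha|\le N$ supported in $\hat\v$.
\item \textbf{Fit.} Apply Corollary~\ref{C1} to $\|T-\sum_uw_ue^{\theta_u}\|_N$ in the variables $\hat\v$. The unknowns are $w\in[0,1]^k$ and the linear and quadratic parts of the $\theta_u$. Take $\varepsilon=1/2$, $\tau=b_n$ and $R=C_0(1+|\hat\v|)^{N/2}$. Keep the best of $\lceil\ln n\rceil$ independent runs.
\item \textbf{Pruning.} For $\S(k,d,Q)$, keep the fitted components whose spectrum lies in $[\underline\lambda/2,2\bar\lambda]$. For $\S_\rho(k,d,Q)$, keep those whose spectrum lies in $[1/2,\rho']$ and which satisfy $|\mu|\le B+1$ and $\|\Sigma-I\|_F\le B+1$. Normalize the weights.
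\end{enumerate}
We return $\phi$ if $b_n>1$, if $\|T\|>R$, or if no positive weight is left. The estimator is a mixture of at most $k$ Gaussians. It uses neither $\v$ nor $d$, and it is polynomial-time for fixed $k$.

\begin{thm}\label{T3}
There is a constant $C$, depending only on $k$, on the bounds of the class and, in the second case, on $\nu$ and $\rho'$, such that for all $n\ge3$ and $1\le d\le Q$,
\begin{align*}
\sup_{s\in\S(k,d,Q)}\E\,d_H^2(s,\hat s)\le\sup_{s\in\S(k,d,Q)}\E\,\|s-\hat s\|_1&\le C(d\ln nQ)^C\,n^{-1/2},\\
\sup_{s\in\S_\rho(k,d,Q)}\E\,d_H^2(s,\hat s)&\le C(d\ln nQ)^C\,n^{-\nu/2}.
\end{align*}
\end{thm}

Consider the regime of Theorem~\ref{T2} and assume (PC). The best exponent of $1/n$ for polynomial-time estimators is then $1/2$ on $\S(k,d,Q)$, and $\min\{1,\rho/(2\rho-2)\}$ on $\S_\rho(k,d,Q)$. For $\rho\le2$, the exponent $1$ cannot be improved by any estimator, by the usual two-point bound. Thus computation has a cost in the exponent exactly when the variance ratio exceeds $2$. It has no such cost for the $L_1$ loss.

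\section{Proof of the approximation result}\label{p:approx}

In this section, $C$ denotes constants depending only on $N$ and $q$, and $K$ denotes quantities bounded by $m^C$. Both may change from line to line. Neither depends on $d$, on $\varepsilon$ or on the forms involved.

\subsection{Random translates}

Let $Z$ be a standard complex Gaussian vector of $\mathbb C^d$. Then $\|f\|^2=\E|f(Z)|^2$, and this also holds for complex coefficients and for entire functions. We write $f_Z(t)=f(Z+t)$. For a real polynomial $z$, let $z(\partial)$ be the associated differential operator. Checking on monomials gives
\begin{equation}\label{adj}
\langle zg,f\rangle=\langle g,z(\partial)f\rangle,\qquad \langle f_Z,z\rangle=(z(\partial)f)(Z).
\end{equation}
We use Gaussian hypercontractivity (Janson, 1997, Chapter~5). If $f=\sum_jf_j$ is the Wiener chaos decomposition of a function of a Gaussian vector, then for $r\ge2$,
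\begin{equation}\label{hyp}
\|f\|_{L_r}^2\le\sum_j(r-1)^j\|f_j\|_{L_2}^2 .
\end{equation}
Together with the Cauchy--Schwarz inequality and (\ref{adj}), this gives for $f,g,z\in\mathcal P$
\begin{equation}\label{basic}
\|fg\|\le C\|f\|\|g\|,\qquad\|z(\partial)f\|\le C\|z\|\|f\|,\qquad\E\|f_Z\|^4\le C\|f\|^4 .
\end{equation}
For the last bound, Jensen's inequality gives $\E\|f_Z\|^4\le\E|f(Z+Z')|^4$, where $Z'$ is an independent copy of $Z$.

Let $E$ be a subspace of $\mathcal P$ and let $Z_1,\dots,Z_L$ be independent copies of $Z$. The \emph{sketch} $\Sk(E)$ is the graded space spanned by the components of the real and imaginary parts of the polynomials $f_{Z_l}$, for $f\in E$ and $l\le L$. Its dimension is at most $CL\dim E$. It contains every form of $E$, since a form is the component of highest degree of its translates. A translation, a product of total degree at most $N$ and an inner product each cost $O(d^N)$ operations.

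\begin{lem}\label{L1}
Let $\dim E\le M$, let $\eta\in(0,1)$, and let $L=\lceil C_1M^2\eta^{-5}\rceil$, where $C_1=C_1(N)$ is large enough. With probability at least $1-\eta$, the following hold for all $f\in E$.
\begin{enumerate}
\item[(a)] $\|f\|\le2\max_l|f(Z_l)|$ and $\max_l\|f_{Z_l}\|\le C(ML/\eta)^{1/2}\|f\|$.
\item[(b)] $\|z(\partial)f\|\le\eta\|z\|\|f\|$ for every form $z$ orthogonal to $\Sk(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(f_b)$ be an orthonormal basis of $E$. The matrix $L^{-1}\sum_lf_b(Z_l)\overline{f_{b'}(Z_l)}$ has mean $I$. By (\ref{hyp}), the expected square of its Frobenius distance to $I$ is at most $CM^2/L$. With probability at least $1-\eta/3$ this distance is at most $1/2$, which gives the first part of (a). The second part follows from Markov's inequality applied to $\sum_{l,b}\|(f_b)_{Z_l}\|^2$.

For (b), let $\Gamma(Z)$ be the symmetric operator on $\mathcal P$ with quadratic form $z\mapsto\sum_b|\langle(f_b)_Z,z\rangle|^2$. By (\ref{adj}), the quadratic form of $\E\,\Gamma(Z)$ is $\sum_b\|z(\partial)f_b\|^2$. The Frobenius norm of $\Gamma(Z)$ is at most its trace $\sum_b\|(f_b)_Z\|^2$, whose second moment is at most $CM^2$ by (\ref{basic}). Hence, with probability at least $1-\eta/3$, the average of the $\Gamma(Z_l)$ is within $\eta^2$ of $\E\,\Gamma(Z)$ in Frobenius norm. This average annihilates every form $z$ orthogonal to $\Sk(E)$. For such a form we obtain $\sum_b\|z(\partial)f_b\|^2\le\eta^2\|z\|^2$, and (b) follows from the Cauchy--Schwarz inequality.
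\end{proof}

\subsection{A well-conditioned parametrization}

The next lemma eliminates the unknown forms of highest degree.

\begin{lem}\label{L2}
Let $W$ be a graded space of dimension at most $K$, and let $y$ be a tuple of at most $K$ forms of degree at most $r$. Suppose that $Z_1,\dots,Z_L$, with $L\le K$, satisfy Lemma~\ref{L1}(a) for $E=\A(W,y)$ and $\eta=1/(8N)$. Let $W'=\Sk(\A(W))$ be built from these points. Then
\begin{equation}\label{split}
y_i=\Theta_i(y')+\sum_ab_{ia}z_a ,
\end{equation}
where
\begin{itemize}
\item $y'$ is a tuple of at most $K$ forms of degree at most $r-1$;
\item the $z_a$ are at most $K$ orthonormal forms of degree $r$;
\item $\Theta_i$ is a homogeneous $W'$-expression of the type of $y_i$, and $b_{ia}=0$ unless $z_a$ has this type.
\end{itemize}
Moreover, for every $W$-expression $H$, the $W'$-expressions $H_\beta$ defined by
$$H\big(\Theta(\zeta')+b\zeta\big)=\sum_\beta H_\beta(\zeta')\,\zeta^\beta$$
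satisfy $\|H_\beta(y')\|\le K\|H(y)\|$.
\end{lem}

\begin{proof}
Let $y'$ consist of the components of degree at most $r-1$ of the real and imaginary parts of all the $(y_i)_{Z_l}$. It includes each $y_i$ of degree less than $r$. Let $\mathcal B=\A(W',y')$, and let $\Pi$ be the orthogonal projection on $\mathcal B$. Since $\mathcal B$ is spanned by $1$ and by forms, $\Pi$ preserves types. Hence $\Pi y_i=\Theta_i(y')$ for some homogeneous $W'$-expression $\Theta_i$. Let $(z_a)$ be an orthonormal basis, made of forms, of the span of the $y_i-\Pi y_i$. These forms have degree $r$ and are orthogonal to $\mathcal B$. With $b_{ia}=\langle y_i,z_a\rangle$, this proves (\ref{split}).

Let $H=\sum_\alpha f_\alpha\zeta^\alpha$ be a $W$-expression, and let $Z$ be one of the $Z_l$. We have
$$H(y)_Z=\sum_\alpha(f_\alpha)_Z\prod_i\big((y_i)_Z\big)^{\alpha_i}.$$
Split each factor into its constant term and its components, expand, and keep the terms of degree $r$ in $t$. The components of $(f_\alpha)_Z$ belong to the complexification of $W'$. Those of $(y_i)_Z$ of degree less than $r$ belong to the complex span of $y'$. So a term belongs to the complexification of $\mathcal B$, unless it uses the component of degree $r$ of some $(y_i)_Z$. That component is $y_i$ itself, and all the other factors are then constant terms, that is, values at $Z$. These remaining terms add up to
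$$\sum_{i:\ \deg y_i=r}\frac{\partial H}{\partial\zeta_i}(y)(Z)\;y_i .$$
Define the formal derivative $\partial_a=\sum_ib_{ia}\,\partial/\partial\zeta_i$. Taking the inner product with $z_a$ gives
\begin{equation}\label{key}
(\partial_aH)(y)(Z_l)=\big\langle H(y)_{Z_l},z_a\big\rangle,\qquad l=1,\dots,L.
\end{equation}
Both $H(y)$ and $(\partial_aH)(y)$ belong to $E$. By Lemma~\ref{L1}(a) and (\ref{key}),
$$\|(\partial_aH)(y)\|\le2\max_l\|H(y)_{Z_l}\|\le K\|H(y)\| .$$
This holds for every $W$-expression, and $\partial_aH$ is again one. Derivatives of order larger than $N$ vanish. Iterating at most $N$ times, we obtain $\|(\partial^\beta H)(y)\|\le K\|H(y)\|$ for all $\beta$. Finally, Taylor's formula gives
$$H_\beta(y')=\frac1{\beta!}(\partial^\beta H)(y-bz)=\sum_\kappa\frac{(-z)^\kappa}{\beta!\,\kappa!}\,(\partial^{\beta+\kappa}H)(y).$$
This sum has at most $K$ nonzero terms, and (\ref{basic}) concludes the proof.
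\end{proof}

Starting from $W_0$, define $W_j=\Sk(\A(W_{j-1}))$ for $j=1,\dots,N$, with new points at each stage. The number of points at stage $j$ is given by Lemma~\ref{L1}, with $\eta=1/(8N)$ and $M=m^{C_j}$. The constants $C_j$ are chosen one after the other, so that $M$ bounds the dimension of the space $E$ met at stage $j$ below. Then $W_0\subset\dots\subset W_N$ and $\dim W_N\le K$. This construction does not use $y$.

\begin{prop}\label{P1}
For every $y=(y_1,\dots,y_m)$, the following holds with probability at least $7/8$. There are $p\le K$ forms $z_1,\dots,z_p$ of norm one, and homogeneous $W_N$-expressions $\Psi_i$ of the type of $y_i$, such that $y_i=\Psi_i(z)$ and
$$[H\circ\Psi]\le K\|H(y)\|\qquad\text{for every $W_0$-expression }H.$$
\end{prop}

\begin{proof}
Put $y^{(0)}=y$. At stage $j$, apply Lemma~\ref{L2} to $W_{j-1}$ and $y^{(j-1)}$ with $r=N-j+1$, and let $y^{(j)}$ be the tuple $y'$ that it produces. The space $\A(W_{j-1},y^{(j-1)})$ is determined by the earlier stages, so it is independent of the new points. Each stage therefore fails with probability at most $1/(8N)$.

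The tuple $y^{(N)}$ is empty. Let $z$ collect the forms $z_a$ of all stages, and let $\Psi$ be the composition of the $N$ substitutions (\ref{split}). Each coefficient of $H\circ\Psi$ is obtained from $H$ by $N$ successive passages from an expression to one of its $H_\beta$. Each passage multiplies the norm of the value by at most $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

Let $K_0=m^C$ be the bound on $p$ in Proposition~\ref{P1}. Set $\eta=\varepsilon/K_1$, where $K_1=m^C$ is chosen below, and set $J=\lceil K_0/\eta^2\rceil$.

\paragraph{The procedure.} Compute $W_N$. For every $p\le K_0$ and every choice of $p$ types, explore the following tree, starting from $U_0=W_N$. For $j=0,\dots,J-1$:
\begin{enumerate}
\item branch over the tuples $u^{(j)}$ of an $\eta$-net of the set of $p$-tuples of forms of $U_j$ with these types and with norms at most one;
\item add to the list the span of the forms of $E_j=\A(W_N,u^{(j)})$;
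\item set $U_{j+1}=U_j+\Sk(E_j)$.
\end{enumerate}
The sketch at level $j$ uses new points, common to all branches. Their number is given by Lemma~\ref{L1} with the parameter $\min\{\eta,1/(8J)\}$.

We have $\dim E_j\le K$ at every level. Hence each level adds at most $(m/\varepsilon)^C$ dimensions, and $\dim U_j\le(m/\varepsilon)^C$ for all $j\le J$. A net is obtained by rounding coordinates towards zero in an orthonormal basis, and it has at most $2^{(m/\varepsilon)^C}$ elements. The bounds on the list and on the cost follow.

\paragraph{Choice of a branch.} Condition on the first $N$ stages and assume the conclusion of Proposition~\ref{P1}. Let $\Pi_j$ be the orthogonal projection on $U_j$. Follow a branch with the types of $z$ such that $\|u_a^{(j)}-\Pi_jz_a\|\le\eta$ for all $a$ and $j$. The tuple $u^{(j)}$ can be chosen before the points of level $j$ are drawn. So, with probability at least $7/8$, Lemma~\ref{L1}(b) holds for each $E_j$ of this branch.

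The spaces $U_j$ increase, hence
$$\sum_{j<J}\sum_a\|(\Pi_{j+1}-\Pi_j)z_a\|^2\le p .$$
There is thus a level $j$ at which the inner sum is at most $\eta^2$. Put $u=u^{(j)}$ and write
$$z_a-u_a=(z_a-\Pi_{j+1}z_a)+(\Pi_{j+1}z_a-u_a).$$
The first term has norm at most one and is orthogonal to $\Sk(E_j)$. The second has norm at most $2\eta$. By Lemma~\ref{L1}(b) and (\ref{basic}),
\begin{equation}\label{stable}
\|(z_a-u_a)(\partial)f\|\le C\eta\|f\|\qquad\text{for all }f\in E_j .
\end{equation}

\paragraph{Proof of (\ref{contract}).} Set $\hat y_i=\Psi_i(u)$. This is a form of $E_j$ of the type of $y_i$. Let $H$ be a $W_0$-expression and let $F=H\circ\Psi$. Then $F(z)=H(y)$, and $F(u)=H(\hat y)$ belongs to $E_j$. Replacing the factors of each monomial one at a time, we can write
$$F(z)-F(u)=\sum_a(z_a-u_a)\,g_a,\qquad\|g_a\|\le K[F]\le K\|F(z)\| .$$
Here we used (\ref{basic}) and Proposition~\ref{P1}. By (\ref{adj}) and (\ref{stable}),
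\begin{align*}
\|F(u)\|^2&=\langle F(z),F(u)\rangle-\sum_a\big\langle g_a,(z_a-u_a)(\partial)F(u)\big\rangle\\
&\le(1+K\eta)\,\|F(z)\|\,\|F(u)\| .
\end{align*}
This last quantity $K$ does not depend on $\eta$. Taking it as $K_1$ gives (\ref{contract}). \qed

\subsection{Proof of Corollary~\ref{C1}}

Let $(w,y)$ be a minimizer, and apply Theorem~\ref{T1} to $y$. With $H=\zeta_i$, we get $\|\hat y_i\|\le(1+\varepsilon)R$. With $H=G(w,\cdot)$, we get $\|G(w,\hat y)\|\le(1+\varepsilon)\|G(w,y)\|$. It is therefore enough to minimize $\|G\|$ within $\tau$ on each space of the list, under these norm constraints, and to keep the best result.

In orthonormal coordinates, $\|G\|^2$ is a polynomial of degree at most $4N$ in at most $K$ variables. Its coefficients are computed in $Kd^N$ operations. The feasible set is a product of intervals and balls, on which $\|G\|$ is Lipschitz with constant $(mR)^C$.

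The solvability of a system of $O(K)$ real polynomial inequalities of bounded degree in $K$ variables can be decided in $K^{O(K)}$ arithmetic operations and comparisons (Renegar, 1992). We use this test for a bisection on the value, and then on each coordinate. After $K\ln(R/\tau)$ tests, we have a box of diameter $\tau/\{2(mR)^C\}$ which contains a feasible point of value within $\tau/2$ of the minimum. The projection of the center of this box on the feasible set is the required point. \qed

\section{Proof of the lower bound}\label{p:lower}

We treat both classes together. Put $\nu_0=1$ for $\S(k,d,Q)$, and $\nu_0=\rho/(\rho-1)<2$ for $\S_\rho(k,d,Q)$. Suppose that a polynomial-time estimator has maximal risk less than $n^{-\nu_0/2-a}$ along a subsequence. Choose $\nu>\nu_0$ and $a'\in(0,1/2)$ such that
$$\nu(1/2+a')<\min\{1,\nu_0/2+a\},$$
and let $p=n^{-1/2-a'}$. Along the subsequence the risk is $o(p^\nu)$, and $p^\nu\ge1/n$. We construct a test which contradicts (PC).

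\subsection{From a graph to a Gaussian mixture}

We use the rejection method of Ma and Wu (2015) and Brennan et al.\ (2018).

\begin{lem}\label{L3}
Let $|\mu|\le1/\ln n$. There is a polynomial-time random map which sends a fair bit to $\mathcal N(0,1)$, and the bit $1$ to $\mathcal N(\mu,1)$, each within total variation $o(n^{-3})$, uniformly in $\mu$.
\end{lem}

\begin{proof}
Let $\ell(x)=\min\{1,e^{\mu x-\mu^2/2}-1\}$, which lies in $[-1,1]$. Given the bit $b$, draw $Y\sim\mathcal N(0,1)$ and accept it with probability $\{1+(2b-1)\ell(Y)\}/2$. Repeat until acceptance, at most $n$ times, and return $0$ if all trials fail.

The truncation at $1$ is active only if $|x|\ge\ln2\cdot\ln n$. Hence $(1+\ell)\phi$ is within $o(n^{-3})$ of $\phi_{\mu,1}$ in $L_1$, and $\int\ell\phi=o(n^{-3})$. Up to this error, the output has density $(1+\ell)\phi$ if $b=1$, and $(1-\ell)\phi$ if $b=0$. The average of these two functions is $\phi$.
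\end{proof}

Take the rows of the adjacency matrix indexed by the first $n$ vertices. Take $\lfloor(d-d^{2/3})/p\rfloor$ columns among the other $n$ vertices, which is possible for large $n$. Let $\v$ be the set of those columns which belong to the clique. Under the alternative, $d-2d^{2/3}\le|\v|\le d$ with probability tending to one. Given $\v$, the rows are independent. Each row equals $1$ on $\v$ with probability $p$, and all the other entries are independent fair bits.

Apply Lemma~\ref{L3} to each entry of row $i$, with a parameter $\mu^{(i)}$. Then complete the row to length $Q=n$ with independent standard Gaussian entries.
\begin{itemize}
\item For $\S(k,d,Q)$, take $\mu^{(i)}=1/\ln n$.
\item For $\S_\rho(k,d,Q)$, take $\mu^{(i)}=g_i\sqrt{(\rho-1)/d}$, where the $g_i$ are independent standard Gaussian variables. With probability tending to one, $|\mu^{(i)}|\le1/\ln n$ for all $i$. Otherwise the test answers arbitrarily.
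\end{itemize}
Up to a total variation error $o(1)$, the result is an $n$-sample of $\phi$ under the null hypothesis. Under the alternative, given $\v$, it is an $n$-sample of $s_\v=(1-p)\phi+p\,\phi'$, where
$$\phi'=\phi_{\mathbf 1_\v/\ln n,\;I}\qquad\text{or}\qquad\phi'=\phi_{0,\;I+(\rho-1)\mathbf 1_\v\mathbf 1_\v^\top/d}$$
in the first and second case respectively. For large $n$ and $|\v|\le d$, both $\phi$ and $s_\v$ belong to the class considered.

\subsection{Proof of Theorem~\ref{T2}}

We first show that $d_H^2(s_\v,\phi)\ge p^\nu$ for large $n$, when $d-2d^{2/3}\le|\v|\le d$. Let $v=\mathbf 1_\v/\sqrt{|\v|}$ and
$$A=\left\{x:\ v\cdot x\ge\sqrt{2\nu\ln(1/p)}\right\}.$$
Then $\int_A\phi\le p^\nu$. In the first case, the mean of $v\cdot x$ under $\phi'$ is equivalent to $\ln n$, so that $\int_As_\v\ge p/2$. In the second case, its variance under $\phi'$ tends to $\rho$, so that $\int_As_\v\ge p^{1+\nu/\rho+o(1)}$. Since $\nu>\nu_0$, in both cases $p^{-\nu}\int_As_\v\to\infty$. The claim follows from
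$$d_H^2(s_\v,\phi)\ge\frac12\left\{\Big(\int_As_\v\Big)^{1/2}-\Big(\int_A\phi\Big)^{1/2}\right\}^2 .$$

Now apply the estimator to the sample, and let $\hat\Delta$ be one minus the average of $\sqrt{\tilde s/\phi}$ at $n^3$ new points drawn from $\phi$. Given $\tilde s$, this variable has mean $d_H^2(\tilde s,\phi)$ and variance at most $n^{-3}$. Reject the null hypothesis when $\hat\Delta>p^\nu/4$.

Along the subsequence, Markov's inequality gives $d_H^2(\tilde s,\phi)=o_P(p^\nu)$ under the null hypothesis. Under the alternative, the triangle inequality gives $d_H^2(\tilde s,\phi)\ge(1-o_P(1))\,p^\nu$. Both error probabilities tend to zero, which contradicts (PC). \qed

\section{Proof of Theorem~\ref{T3}}\label{p:adapt}

From now on, $C$ may depend on $k$, on the bounds of the class, on $\nu$ and on $\rho'$. We may assume that $b_n\le1$, since the result is trivial otherwise.

\paragraph{Control of the moments.} Each $\mathrm{He}_\alpha(X_1)$ with $|\alpha|\le N$ involves at most $N$ coordinates. Its $L_r$ norm is thus at most $Cr^{N/2}$ for $r\ge2$. The Marcinkiewicz--Zygmund inequality bounds the $L_r$ norm of $\hat h_\alpha-h_\alpha$ by $Cr^{(N+1)/2}n^{-1/2}$. Take $r$ of order $\ln nQ$, and apply Markov's inequality and a union bound. With probability at least $1-1/n$,
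$$\max_{|\alpha|\le N}|\hat h_\alpha-h_\alpha|\le b_n .$$
We work on this event. Since $h_\alpha=0$ unless $\alpha$ is supported in $\v$, we have $\hat\v\subset\v$. If $\alpha$ is not supported in $\hat\v$, then $|h_\alpha|\le2b_n$. Hence $\|F_s-T\|_N\le2(d+1)^{N/2}b_n$, and $\|T\|\le R$ if $C_0$ is large enough.

Setting $t_j=0$ for $j\notin\hat\v$ is an orthogonal projection which fixes $T$. It maps $F_s$ to a feasible function of the fitting step. The minimum in that step is therefore at most $\|F_s-T\|_N$. Let $\hat F=\sum_u\hat w_ue^{\hat\theta_u}$ be the fit, and let $D=F_s-\hat F$. By Corollary~\ref{C1}, except on a further event of probability at most $1/n$,
$$\|D\|_N\le Cd^Cb_n .$$
The function $D$ is a combination of $2k$ exponentials, whose exponents have norm at most $Cd^C$. Below, $\delta$ denotes quantities bounded by $Cd^Cb_n$. We may assume that they are smaller than any given constant.

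\paragraph{Control of each cluster.} Fix $r\ge2$, to be chosen later. Link two of the $2k$ exponents when their distance is less than a small constant $c_0$, and call the connected components \emph{clusters}. A cluster $S$ has diameter at most $2kc_0$. Let $D_S$ be the part of $D$ indexed by $S$. Lemma~\ref{L5}(ii) gives $\|D_S\|_N\le\delta$.

If $S$ contains no true component, its total fitted weight is $|D_S(0)|\le\delta$.

Suppose now that $S$ contains a true component $\theta_0$, with parameters $(\mu_0,\Sigma_0)$ and density $\phi_S$. If $c_0$ is small enough, all the fitted components of $S$ survive the pruning. Write the signed combination of densities corresponding to $D_S$ as $f_S\phi_S$. After the change of variables $x=\mu_0+\Sigma_0^{1/2}x'$, its generating function is
$$\tilde D(t)=\big(e^{-\theta_0}D_S\big)\big(\Sigma_0^{-1/2}t\big).$$
By (\ref{basic}) and the bound on $\Sigma_0^{-1}$, we have $\|\tilde D\|_N\le\delta$. The exponents of $\tilde D$ have norm at most $Cc_0$.

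In the new variables, $f_S$ is square integrable for the standard Gaussian measure. Its chaos of order $j$ has the same norm as the part of degree $j$ of $\tilde D$. Choose $c_0$ small enough, depending on $r$, for Lemma~\ref{L5}(i) to apply to $\tilde D(\sqrt{r-1}\,\cdot)$. Then (\ref{hyp}) gives
$$\|f_S\|_{L_r(\phi_S)}\le\|\tilde D(\sqrt{r-1}\,\cdot)\|\le C\|\tilde D\|_N\le\delta .$$

Let $\hat s_0$ be the pruned mixture before normalization. We have shown that
\begin{equation}\label{dec}
s-\hat s_0=\sum_{j\le2k}f_j\phi_j,\qquad\|f_j\|_{L_r(\phi_j)}\le\delta,
\end{equation}
where each $\phi_j$ is a Gaussian density satisfying the pruning constraints. A surviving component from a cluster with no true component appears in (\ref{dec}) with a constant $f_j$.

\paragraph{The class $\S(k,d,Q)$.} Take $r=2$. By (\ref{dec}), $\|s-\hat s_0\|_1\le\delta$. The mass of $\hat s_0$ is then within $\delta$ of $1$, so that $\|s-\hat s\|_1\le\delta$. The exceptional events add at most $4/n$ to the expectation. Since $d_H^2(s,\hat s)\le\|s-\hat s\|_1$, the first bound is proved.

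\paragraph{The class $\S_\rho(k,d,Q)$.} Choose $\nu'$ with $\nu<\nu'<\rho'/(\rho'-1)$, and then $r\ge2$ such that $\nu/r+(\nu-1)/(\nu'-1)\le1$. Let $\phi_*$ be a true component of weight at least $1/k$, so that $s\ge\phi_*/k$. Since $1\le\nu\le2$,
$$\big(\sqrt s-\sqrt{\hat s_0}\big)^2\le\min\left\{|s-\hat s_0|,\frac{|s-\hat s_0|^2}{s}\right\}\le|s-\hat s_0|^\nu s^{1-\nu}.$$
By (\ref{dec}) and H\"older's inequality,
$$\int\big(\sqrt s-\sqrt{\hat s_0}\big)^2\le C\sum_j\int|f_j|^\nu\Big(\frac{\phi_j}{\phi_*}\Big)^{\nu-1}\phi_j
\le C\delta^\nu\sum_j\Big(\int\phi_j^{\nu'}\phi_*^{1-\nu'}\Big)^{\frac{\nu-1}{\nu'-1}} .$$
Let $\Delta=\mu_j-\mu_*$, and let $\lambda_1,\dots,\lambda_Q$ be the eigenvalues of $\Sigma_*^{-1}\Sigma_j$. They lie in $[1/(2\rho),\rho']$, where $\nu'-(\nu'-1)\lambda$ is bounded away from zero. A Gaussian integration gives
\begin{align*}
\ln\int\phi_j^{\nu'}\phi_*^{1-\nu'}={}&\frac{\nu'(\nu'-1)}2\,\Delta^\top\{\nu'\Sigma_*-(\nu'-1)\Sigma_j\}^{-1}\Delta\\
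&-\frac12\sum_i\Big[\ln\{\nu'-(\nu'-1)\lambda_i\}+(\nu'-1)\ln\lambda_i\Big].
\end{align*}
The bracket vanishes to second order at $\lambda_i=1$. The right side is therefore at most $C|\Delta|^2+C\|\Sigma_j-\Sigma_*\|_F^2\le C$. Normalizing $\hat s_0$ moves its square root by at most $\delta$ in $L_2$. Thus $d_H^2(s,\hat s)\le C\delta^\nu$ outside an event of probability at most $2/n$, which proves the second bound. \qed

\section{Conclusion}

We have shown that every polynomial model of fixed format can be fitted with relative error $1+\varepsilon$, in time linear in the size of the data. For Gaussian mixtures, this makes the method of moments a polynomial-time estimator with no assumption of separation or minimal weight. Under the planted clique conjecture, its exponent in $n$ is optimal among polynomial-time estimators, and it can be half of the exponent of penalized maximum likelihood.

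The procedure is a theoretical one: its constants are large, and we have not optimized the powers of $d$ and $Q$. The number of components is fixed throughout. Adaptation to the regularity of a multivariate density requires this number to grow with $n$, and is not addressed here.

\appendix
\section{Appendix: moments of sums of Gaussians}

In this appendix $N=4^k$, and the constants depend only on $k$ unless stated otherwise. For an entire function $g$ of one variable, put $|g|_N=\max_{l\le N}|g^{(l)}(0)|/l!$. The differential operator in the next lemma is taken from Liu and Moitra (2022), who use it to compare moments with total variation.

\begin{lem}\label{L4}
Let $g(x)=\sum_{i\le2k}c_ie^{a_ix+b_ix^2}$, with complex parameters, and let $\Lambda=1+\max_i(|a_i|+|b_i|)$. Then
\begin{equation}\label{ode}
\mathcal D_{2k}^{2^{2k-1}}\cdots\mathcal D_2^{2}\,\mathcal D_1\,g=0,\qquad\mathcal D_i=\frac{d}{dx}-a_i-2b_ix .
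\end{equation}
Moreover, for every $\varrho>0$, we have $\sup_{|x|\le\varrho}|g(x)|\le C_\varrho e^{C_\varrho\Lambda}|g|_N$.
\end{lem}

\begin{proof}
Applied to a polynomial multiple of $e^{a_jx+b_jx^2}$, the operator $\mathcal D_i$ differentiates the polynomial if $i=j$. Otherwise it raises the degree by at most one. After the first $i-1$ factors in (\ref{ode}), the $i$-th polynomial has degree at most $2^{i-1}-1$, so the next factor annihilates it. This proves (\ref{ode}).

The equation has order $M=4^k-1$ and leading coefficient one. For $|x|\le\varrho$, the coefficient of $g^{(l)}$ is at most $C_\varrho\Lambda^{M-l}$ in modulus. The vector $(\Lambda^{-l}g^{(l)})_{l<M}$ therefore solves a linear system whose matrix has norm at most $C_\varrho\Lambda$. Gronwall's lemma along rays gives the bound.
\end{proof}

\begin{lem}\label{L5}
Let $D=\sum_{i\le2k}c_ie^{\theta_i}$, where the $c_i$ are real and the $\theta_i$ are real polynomials of degree at most two with $\theta_i(0)=0$, in any number of variables.
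\begin{enumerate}
\item[(i)] There is $c>0$ such that $\|D\|\le C\|D\|_N$ whenever $\max_i\|\theta_i\|\le c$.
\item[(ii)] Let $A\ge2$ and let $S$ be a set of indices. Suppose that $\max_i\|\theta_i\|\le A$, and that $\|\theta_i-\theta_j\|\ge1/A$ for all $i\in S$ and $j\notin S$. Then $D_S=\sum_{i\in S}c_ie^{\theta_i}$ satisfies $\|D_S\|_N\le A^C\|D\|_N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be a standard complex Gaussian vector, and consider $g(x)=D(xZ)$. It has the form of Lemma~\ref{L4}, where $a_i$ and $b_i$ are the values at $Z$ of the linear and quadratic parts of $\theta_i$. Its $l$-th Taylor coefficient is the value at $Z$ of the part of degree $l$ of $D$. By (\ref{hyp}), $\E|g|_N^4\le C\|D\|_N^4$.

(i) By (\ref{hyp}), the $L_r$ norms of $a_i$ and $b_i$ are at most $Crc$ for all $r\ge2$. Let $C'$ be the constant of Lemma~\ref{L4} for $\varrho=1$. If $c$ is small enough, $\E e^{4C'\Lambda}\le C$. The Cauchy--Schwarz inequality then gives
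$$\|D\|^2=\E|g(1)|^2\le C\,(\E e^{4C'\Lambda})^{1/2}(\E|g|_N^4)^{1/2}\le C\|D\|_N^2 .$$

(ii) We first work in one variable. Consider all complex parameters such that
\begin{equation}\label{sep}
|a_i|+|b_i|\le A\ \text{ for all }i,\qquad|a_i-a_j|+|b_i-b_j|\ge1/A\ \text{ for }i\in S,\ j\notin S .
\end{equation}
Let $\Phi(A)$ be the best constant in the inequality $|g_S|_N\le\Phi(A)|g|_N$ over these parameters, where $g_S$ is the part of $g$ indexed by $S$. We claim that $\Phi(A)$ is finite.

Otherwise there is a sequence along which $|g|_N/|g_S|_N\to0$. We may assume that each pair $(a_i,b_i)$ converges. Group the indices according to their limit. By (\ref{sep}), each group $I$ lies in $S$ or in its complement. Rescale the coefficients $c_i$ so that $\max_I|g_I|_N=1$. Then $|g_S|_N\le2k$, so that $|g|_N\to0$. By Lemma~\ref{L4}, $g\to0$ locally uniformly.

Apply Lemma~\ref{L4} to each $g_I$, adding null terms with exponents from $I$ if necessary. The functions $g_I$ are locally bounded, so they converge along a subsequence. At least one limit is nonzero. If $(a,b)$ is the limit pair of $I$, then by (\ref{ode}) the limit of $g_I$ is annihilated by a power of $d/dx-a-2bx$. It is thus a polynomial multiple of $e^{ax+bx^2}$. These limits add up to zero. This is impossible, because distinct functions $e^{ax+bx^2}$ are linearly independent over $\mathbb C[x]$. The claim is proved.

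The function $\Phi$ is nondecreasing, and it is semialgebraic by the Tarski--Seidenberg theorem. A semialgebraic function of one variable has at most polynomial growth (Bochnak et al., 1998, Section~2.6). Hence $\Phi(A)\le A^C$ for $A\ge2$.

We return to $g(x)=D(xZ)$. The inequality of Carbery and Wright (2001) states that a nonzero real polynomial $f$ of degree at most $j$ in a Gaussian vector satisfies $\mathbb P(|f|\le\eta\,\E|f|)\le Cj\eta^{1/j}$, with an absolute constant $C$. Apply it to $|\theta_i(Z)-\theta_j(Z)|^2$, and apply Markov's inequality to $a_i$ and $b_i$. For any $\eta>0$, we obtain an event $\mathcal E$ of probability at least $1-\eta$ on which (\ref{sep}) holds with $C_\eta A$ in place of $A$.

Let $D_{S,l}$ be the part of degree $l\le N$ of $D_S$. By (\ref{hyp}) and the Cauchy--Schwarz inequality,
$$\E\big[|D_{S,l}(Z)|^2\mathbf 1_{\mathcal E^c}\big]\le C\sqrt\eta\,\|D_{S,l}\|^2 .$$
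Choose $\eta$ so that $C\sqrt\eta\le1/2$. Then
$$\|D_{S,l}\|^2\le2\,\E\big[|g_S|_N^2\mathbf 1_{\mathcal E}\big]\le2\,\Phi(C_\eta A)^2\,\E|g|_N^2\le A^C\|D\|_N^2 .$$
Summing over $l\le N$ proves (ii).
\end{proof}

\end{document}
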